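\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}
\newcommand{\cS}{\mathcal S}
\newcommand{\ins}{e_{\mathrm{ins}}}
\newcommand{\get}{e_{\mathrm{get}}}

\title{Dynamic Matrix Inverse: Breaking the Hinted Matrix-Vector Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic matrix inverse problem, an $n\times n$ matrix changes one entry at a time and we must report entries or rows of its inverse. Dynamic determinant, rank, reachability and maximum matching size all reduce to it. With the matrix multiplication bounds of 2026, the algorithm of van den Brand, Nanongkai and Saranurak [FOCS'19] has exponent $1.309913\ldots$ for updates and entry queries, and Sankowski's algorithm [FOCS'04] has exponent $1.5$ for updates and row queries. The hinted matrix-vector conjectures predict that only faster matrix multiplication can lower these exponents.

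We lower both without faster matrix multiplication. We give deterministic algorithms with worst-case cost (i) $O(n^{1.309908})$ per update and entry query, over every field of fixed positive characteristic, and (ii) $O(n^{1.49})$ per update and row query, over every field. We also refute all three conjectures at the parameters from which the matching lower bounds were derived. They were previously known to fail only for much thinner hints.

The main tool is a data structure for the product of an $n\times n^\tau$ and an $n^\tau\times n$ matrix, for any $\tau\le0.85$. It is built polynomially faster than the best known algorithm computes the product, and it is queried polynomially faster than by inner products. It combines Strassen's tensor with a local version, based on Reed--Muller codes, of the separation lemma behind the bound $\omega\le9/4$.
\end{abstract}

\section{Introduction}

The \emph{dynamic matrix inverse} problem asks for a data structure that stores a non-singular $n\times n$ matrix $A$ over a field, accepts updates to $A$, and answers queries about $A^{-1}$. An \emph{element update} changes one entry of $A$ and a \emph{column update} changes one column. An \emph{element}, \emph{row} or \emph{column query} returns the corresponding part of $A^{-1}$. We count field operations, and all bounds are worst-case. Since the work of Sankowski \cite{San04,San07}, this problem has been the algebraic route to dynamic determinant, rank, reachability and matching.

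Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. Van den Brand, Nanongkai and Saranurak \cite[Theorem~4.2]{BNS19} support element updates and element queries with exponent
\begin{equation}\label{eq:old}
\min_{0\le\sigma\le\tau\le1}\max\{\sigma+\tau,\ \omega(1,\sigma,\tau)-\sigma,\ \omega(1,1,\tau)-\tau\}.
\end{equation}
They also introduced three \emph{hinted matrix-vector conjectures}. Under these conjectures, \eqref{eq:old} is optimal, and so is Sankowski's trade-off for element updates and row queries.

The value of \eqref{eq:old} was about $1.407$ in 2019. It dropped in 2026, when OpenAI proved $\omega\le9/4$ \cite{OAI26a}, Uzna\'nski extended the proof to rectangular matrices \cite{Uzn26}, and Amanov, van den Berg and Zuiddam obtained these bounds over every field \cite{ABZ26}. With the new bounds, \eqref{eq:old} becomes $1.309913\ldots$; see \cite[Section~7]{Uzn26}, where it is rounded to $1.30992$. The exponent for row queries becomes $1.5$. Matching lower bounds for matrix multiplication have since been announced \cite{OAI26b,VW26}, so no further progress is expected from that direction.

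Alman and Vassilevska Williams \cite{AV26} recently showed that the hinted conjectures fail for \emph{thin} hints. In Majdoddin's extension \cite{Maj26}, the inner dimension of the relevant product can be as large as $n^{0.172}$. The bottlenecks of dynamic matrix inverse lie at inner dimensions $n^{0.5}$ and $n^{0.807}$, where these results do not apply. \emph{Do the conjectures hold at the parameters that matter for dynamic matrix inverse? If not, can the algorithms be improved?}

We show that the conjectures fail at these parameters, and we improve the algorithms.

\subsection{Algorithmic Results (Details in Section~\ref{sec:inverse})}

Figure~\ref{fig:results} lists the new bounds. The first row improves the element update theorem of \cite{BNS19}. The gain in the exponent is small, about $5\cdot10^{-6}$, but it is a polynomial speed-up over a bound that was conjectured to be optimal. The result needs positive characteristic, which suffices for reachability, cycle detection and matching (Corollary~\ref{cor:apps}). We do not obtain it in characteristic zero.

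The second row holds over every field. The formulas of \cite{San04,BNS19} cannot go below $n^{1.5}$ for this variant, whatever the cost of matrix multiplication.

\begin{figure}[h]
\centering\small
\begin{tabular}{llll}
\toprule
Update, query & Field & Previous exponent & New bound\\
\midrule
element, element & characteristic $p>0$ & $1.309913\ldots$ \cite{BNS19} & $O(n^{1.309908})$\\
element, row or column & any & $1.5$ \cite{San04} & $O(n^{1.49})$\\
element, fast element & characteristic $p>0$ & $1.5$, query $0.5$ \cite{San04} & $O(n^{1.49})$, query $O(n^{0.49})$\\
\bottomrule
\end{tabular}
\caption{The bounds of Theorems~\ref{thm:element} and~\ref{thm:row}. Previous algorithms are evaluated with the matrix multiplication bounds of \cite{Uzn26,ABZ26}. The characteristic $p$ is a constant.}
\label{fig:results}
\end{figure}

\paragraph{Techniques (more in Section~\ref{sec:overview}).}
Both algorithms use a \emph{product structure}: a data structure that is given two matrices and answers queries about their product without computing it. The first such structure to beat both obvious solutions is due to \cite{AV26}. It precomputes a small part of a recursive bilinear algorithm and evaluates the rest on demand, and we follow this plan. We reach larger inner dimensions by using Strassen's tensor in place of Sch\"onhage's identity, and by multiplying the blocks with the fastest rectangular algorithm. The price is that Strassen's tensor yields many products that share an input. The known way of separating them \cite{OAI26a} makes every output depend on all subproblems, which is too expensive for an element query. We give a separation in which each output depends on only $n^{o(1)}$ subproblems.

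\subsection{Results on Lower Bounds (Details in Section~\ref{sec:lower})}

The v-hinted and Mv-hinted Mv conjectures concern hints of size $n^\tau$. We refute them for all $\tau\le1/2$, and we beat the best known algorithms for all $\tau\le0.85$. We refute the uMv-hinted uMv conjecture in a neighbourhood of the parameters that balance \eqref{eq:old}.

For column updates and row queries, the exponent of \cite[Theorem~4.1]{BNS19} is now $1.5$, and we do not improve it. Although the conjecture that supported this bound is false, we prove that the bound is optimal for algebraic algorithms (Theorem~\ref{thm:column}).

\subsection{Other Related Work}

The algorithm of \cite{AV26} was simplified in \cite{KL26,CIMY26}, with a focus on 3SUM and APSP. The separation lemma is \cite[Proposition~3.1]{OAI26a}; variants appear in \cite{Uzn26,ABZ26,Lu26}. Its combination with Strassen's tensor \cite{Str87} is used in \cite{ABZ26} to obtain $\omega<2.3212$. Our local separation rests on the disjoint recovery sets of Reed--Muller codes, a standard tool for batch codes \cite{IKOS04}. We reuse independent copies across the levels of a recursion as in Sch\"onhage's asymptotic sum inequality \cite{Sch81}.

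\section{Overview of the Algorithms}\label{sec:overview}

\paragraph{Reduction to product structures (Section~\ref{sub:reduction}).}
An element update adds one outer product to $A^{-1}$. The algorithm behind \eqref{eq:old} can be viewed as keeping an old explicit inverse, a product $UV$ that collects up to $n^\tau$ outer products, and a buffer of the last $n^\sigma$ updates. Each operation reads $n^\sigma$ entries of $UV$, at cost $n^\tau$ each. The other two terms of \eqref{eq:old} pay for emptying the buffer and for multiplying out $UV$. Suppose that we can preprocess $U$ and $V$ in less time than it takes to multiply them, and then read an entry of $UV$ in less than $n^\tau$ time. Then we can increase both $\sigma$ and $\tau$ slightly, and all three terms decrease.

\paragraph{Rare and popular products (Section~\ref{sub:contraction}).}
Strassen's tensor rests on the identity
\[
\sum_{k=1}^q x_k(y_0+y_k)-\Bigl(\sum_{k=1}^qx_k\Bigr)y_0=\sum_{k=1}^qx_ky_k .
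\]
Call the subtracted term product $0$. The $L$-th tensor power has one product for each string in $\{0,\dots,q\}^L$, and a typical string has $L/(q+1)$ zeros. An output uses the identity at only $m$ of the $L$ positions, and all its zeros lie there. After a change of basis, its products with noticeably more than $m/q$ zeros collapse to far fewer than $q^m$ terms, where $q^m$ is the length of the inner product that the output represents. We evaluate these on demand. If $m/q$ is well below $L/(q+1)$, the remaining products are rare among all strings, and we precompute them.

\paragraph{Local separation (Sections~\ref{sub:separation} and~\ref{sub:combine}).}
This gives one matrix-vector product for each $m$-subset of the positions. All of them use the same array, but each reads it as a matrix in a different way. To assemble them into one matrix product, we encode several arrays with a Reed--Muller code. Each array can be recovered from many disjoint lines of the code, and we let each line serve a different column. An entry then depends only on the points of one line.

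\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, $\I$ for the identity matrix, and $B_{I,J}$ for the matrix formed by the rows $I$ and columns $J$ of $B$. Indices may repeat. The bracket $[E]$ is $1$ if the statement $E$ holds and $0$ otherwise. The field is fixed. A task has \emph{exponent} $e$ if for every $\varepsilon>0$ it can be implemented with $O(n^{e+\varepsilon})$ field operations. Index computations add only polylogarithmic factors on a RAM.

\paragraph{Fast matrix multiplication.}
Let $W$ be the symmetric function that, for $a\ge b\ge c>0$, is given by
\[
W(a,b,c)=\begin{cases}a+b&\text{if }c(a+b)\le ab,\\[2pt] \dfrac{(ab+bc+ca)^2}{4abc}&\text{otherwise.}\end{cases}
\]
By the AM--GM inequality, the second expression is always an upper bound on $W$. We have $W(1,\tau,1)=2$ for $\tau\le1/2$ and $W(1,\tau,1)=1+\tau+1/(4\tau)$ for $\tau\ge1/2$.

\begin{fact}[\cite{Uzn26,ABZ26}]
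Over every field, $\omega(a,b,c)\le W(a,b,c)$. In particular, matrix inversion has exponent $9/4$.
\end{fact}

\paragraph{Counting strings.}
Let $H(\mu)=-\mu\ln\mu-(1-\mu)\ln(1-\mu)$ and $D(\varphi\|\psi)=\varphi\ln\frac\varphi\psi+(1-\varphi)\ln\frac{1-\varphi}{1-\psi}$. We use the bounds $e^{NH(\mu)}/(N+1)\le\binom N{\mu N}\le e^{NH(\mu)}$ and the Chernoff bound. The latter says that a binomial variable with parameters $N,\psi$ is at least $\varphi N$ (for $\varphi\ge\psi$), or at most $\varphi N$ (for $\varphi\le\psi$), with probability at most $e^{-ND(\varphi\|\psi)}$.

\paragraph{Worst-case bounds.}
The following is proved by running two copies of an algorithm out of phase.

\begin{fact}[{\cite[Theorem~B.1]{BNS19}}]\label{fact:worst}
Suppose that a dynamic algorithm can be reset at cost $r$, and that during the first $t$ updates after a reset it has update cost $u$ and query cost $u'$. Then there is an algorithm with worst-case update cost $O(u+r/t)$ and query cost $O(u')$.
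\end{fact}

\section{Dynamic Matrix Inverse}\label{sec:inverse}

This section proves the two main results. In both, the matrix is promised to stay non-singular, the algorithm is deterministic, and the preprocessing has exponent $9/4$.

\begin{theorem}\label{thm:element}
Over a field of fixed positive characteristic, the inverse of an $n\times n$ matrix can be maintained with $O(n^{1.309908})$ field operations per element update and per element query, in the worst case.
\end{theorem}

\begin{theorem}\label{thm:row}
Over any field, the inverse of an $n\times n$ matrix can be maintained with $O(n^{1.49})$ field operations per element update and per row or column query, in the worst case. In fixed positive characteristic, the same algorithm answers element queries with $O(n^{0.49})$ operations.
\end{theorem}

Section~\ref{sub:reduction} reduces both theorems to a static problem. Sections~\ref{sub:contraction} and~\ref{sub:separation} give the two ingredients of its solution, and Section~\ref{sub:combine} combines them.

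\subsection{Product Structures Imply Dynamic Matrix Inverse}\label{sub:reduction}

\begin{definition}
A \emph{$(P,Q)$-structure for the shape $(a,b,c)$} preprocesses an $n^a\times n^b$ matrix $U$ and an $n^b\times n^c$ matrix $V$ with exponent $P$, and then returns any row of $UV$ with exponent $c+Q$. It is \emph{local} if it also returns any entry of $UV$ with exponent $Q$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Let $0<\tau_1\le\tau_2\le\tau_3\le1$, and suppose that there is a $(P,Q)$-structure for the shape $(1,\tau_2,1)$. Put
\[
\ins=\max\{P-\tau_2,\ W(1,\tau_3,1)-\tau_3\},\qquad \get=\max\{\tau_2,\ \tau_3-\tau_2+Q\}.
\]
After one matrix inversion, $A^{-1}$ can be maintained under element updates with either of the following worst-case guarantees.
\begin{enumerate}
\item[(a)] Updates have exponent $\max\{\ins,1+\get\}$, and row and column queries have exponent $1+\get$. If the structure is local, element queries have exponent $\get$.
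\item[(b)] If the structure is local, updates have exponent $\max\{\ins,\ \tau_1+\get,\ W(1,\tau_3,\tau_1)-\tau_1\}$, and element queries have exponent $\tau_1+\get$.
\end{enumerate}
\end{theorem}

We first show how to maintain a growing sum of outer products. Let $t_i$ be the largest power of two that is at most $n^{\tau_i}$.

\begin{lemma}\label{lem:sum}
In the setting of Theorem~\ref{thm:reduction}, given $B^{(0)}\in\F^{n\times n}$, we can maintain $B^{(t)}=B^{(0)}+\sum_{s\le t}u_sv_s^\top$ with the following worst-case exponents:
\begin{itemize}
\item $\ins$ for inserting the next pair $(u_t,v_t)$;
\item $1+\get$ for reading a row or a column, and $\get$ for reading an entry if the structure is local;
\item $W(1,\tau_3,\tau_1)$ for reading up to $t_1$ rows or columns at once.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\in\{2,3\}$, cut the sequence of pairs into consecutive \emph{$i$-blocks} of length $t_i$. The outer products in an $i$-block sum to a product of an $n\times t_i$ and a $t_i\times n$ matrix. When a $2$-block is complete, we build product structures for this product and for its transpose. When the $k$-th $3$-block is complete, we compute its product and add it to $B^{((k-1)t_3)}$, writing $B^{(kt_3)}$ into a new array. The work for an $i$-block is spread evenly over the next $t_i$ insertions. This gives the exponent $\ins$. Note that $\ins\ge1$, which covers storing the pair.

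At time $t$, all $i$-blocks up to position $p_i=\max\{0,(\lfloor t/t_i\rfloor-1)t_i\}$ are processed. Since $t_2$ divides $t_3$, we have $p_3\le p_2$. Moreover $t-p_i<2t_i$. Hence $B^{(t)}$ is the sum of the explicit matrix $B^{(p_3)}$, at most $2t_3/t_2$ processed $2$-blocks, and at most $2t_2$ further outer products. Reading each summand separately gives the bounds for rows, columns and entries.

To read $t_1$ rows at once, write $B^{(t)}-B^{(p_3)}$ as a product with inner dimension less than $2t_3$. Then multiply the requested rows of the left factor by the right factor. Columns are symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
(a) We keep $B=A^{-1}$ in the structure of Lemma~\ref{lem:sum}. By the Sherman--Morrison formula, adding $c$ to $A_{i,j}$ adds
\[
-\frac{c}{1+cB_{j,i}}\,B_{[n],i}\,B_{j,[n]}
\]
to $B$. So an update reads one row and one column and inserts one pair.

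(b) We keep $B=\bar A^{-1}$ in the structure of Lemma~\ref{lem:sum}, where $\bar A$ is the matrix at the last reset. Suppose that $k\le t_1$ updates have arrived since then, and that the $s$-th of them added $c_s$ at position $(i_s,j_s)$. Put $I=(i_1,\dots,i_k)$, $J=(j_1,\dots,j_k)$, $C=\operatorname{diag}(c_1,\dots,c_k)$ and $N=\I+B_{J,I}C$. Then $\det N=\det A/\det\bar A\ne0$, and the Woodbury identity gives
\begin{equation}\label{eq:woodbury}
A^{-1}=B-B_{[n],I}\,CN^{-1}B_{J,[n]}.
\end{equation}
We store $N^{-1}$ explicitly. An update appends a row and a column to $N$, and we obtain them from $2k+1$ entries of $B$. Since $N$ is invertible before and after, the block inversion formula updates $N^{-1}$ with $O(k^2)$ operations. By \eqref{eq:woodbury}, an element query needs $2k+1$ entries of $B$ and $O(k^2)$ further operations. As $\tau_1\le\get$, both have exponent $\tau_1+\get$.

To reset, we read $B_{[n],I}$ and $B_{J,[n]}$ and multiply the former by $CN^{-1}$. Both steps have exponent $W(1,\tau_3,\tau_1)$. By \eqref{eq:woodbury}, $k$ insertions then turn $B$ into $A^{-1}$. A reset therefore has exponent $\max\{W(1,\tau_3,\tau_1),\tau_1+\ins\}$. Fact~\ref{fact:worst} with $t=t_1$ completes the proof.
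\end{proof}

\subsection{Partial Evaluation of Contractions}\label{sub:contraction}

Fix an integer $q\ge2$. Let $\cS$ be a family of $m$-element subsets of $[L]$. For $S\in\cS$ put $\bar S=[L]\setminus S$. If $i$ is a string indexed by $\bar S$ and $k$ is a string indexed by $S$, then $(i,k)$ denotes the combined string indexed by $[L]$.

\begin{definition}
A \emph{contraction instance} on $\cS$ with \emph{block size} $(N_1,N_2,N_3)$ consists of matrices $X(w)\in\F^{N_1\times N_2}$ for $w\in[q]^L$, and $Y_S(k)\in\F^{N_2\times N_3}$ for $S\in\cS$ and $k\in[q]^S$. Its \emph{outputs} are the matrices
\[
Z(S,i)=\sum_{k\in[q]^S}X(i,k)\,Y_S(k)\qquad(S\in\cS,\ i\in[q]^{\bar S}).
\]
\end{definition}

Computing one entry of an output directly costs $q^mN_2$ operations. The next lemma beats this by an exponential factor in $m$ when $\varphi>1/q$.

\begin{lemma}\label{lem:contraction}
Let $m=\mu L$ and $1/q\le\varphi<1$, and suppose that $\nu=\mu\varphi\le1/(q+1)$. A contraction instance can be preprocessed with at most $e^{L(H(\nu)+(1-\nu)\ln q)}$ multiplications of an $N_1\times N_2$ by an $N_2\times N_3$ matrix, and
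\[
O\Bigl(L(q+1)^LN_2(N_1+N_3)+L\tbinom Lm q^{L-m}(q+1)^mN_2N_3\Bigr)
\]
further operations. Afterwards, any entry of any output can be computed with
\[
O\bigl((q+1)^m+q^me^{-mD(\varphi\|1/q)}N_2\bigr)
\]
operations.
\end{lemma}

\begin{proof}
Let $\Sigma=\{0,1,\dots,q\}$. A fixed linear map can be applied along each of the $L$ coordinates of an array of side at most $q+1$, one coordinate after the other, with $O(L(q+1)^L)$ operations on the entries of the array. We use this three times.

\paragraph{Encoding.}
Extend $X$ to an array $\hat X$ on $\Sigma^L$ by applying $(x_1,\dots,x_q)\mapsto(-\sum_kx_k,x_1,\dots,x_q)$ along each coordinate. Then $\hat X=X$ on $[q]^L$, and for every position $l$ and every choice of the other letters of $w$,
\begin{equation}\label{eq:parity}
\sum_{w_l\in\Sigma}\hat X(w)=0 .
\end{equation}
For $w\in\Sigma^L$, let $\hat Y(w)$ be the sum of $Y_S(w|_S)$ over all $S\in\cS$ on which $w$ has no zero. To compute $\hat Y$, place $Y_S(k)$ at the string that equals $k$ on $S$ and $0$ elsewhere, and fill the rest of the array with zeros. Then apply $(y_0,\dots,y_q)\mapsto(y_0,y_0+y_1,\dots,y_0+y_q)$ along each coordinate.

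We claim that
\begin{equation}\label{eq:identity}
Z(S,i)=\sum_{k\in\Sigma^S}\hat X(i,k)\,\hat Y(i,k).
\end{equation}
Expand $\hat Y$ as a sum over $S'\in\cS$. If $S'\ne S$, there is a position $l\in S\setminus S'$, because the two sets have the same size. The term of $\hat Y$ that belongs to $S'$ does not depend on $k_l$, so its contribution vanishes by \eqref{eq:parity}. The term that belongs to $S$ is present exactly when $k\in[q]^S$, and it contributes $Z(S,i)$.

Call a string \emph{rare} if it has fewer than $\varphi m=\nu L$ zeros, and \emph{popular} otherwise. Since $i$ has no zeros, $(i,k)$ is rare exactly when $k$ is.

\paragraph{Rare strings.}
We compute and store $\hat X(w)\hat Y(w)$ for all rare $w\in\Sigma^L$. By the Chernoff bound, the number of these strings is at most
\[
(q+1)^Le^{-LD(\nu\|1/(q+1))}=e^{L(H(\nu)+(1-\nu)\ln q)}.
\]

\paragraph{Popular strings.}
For $k\in\Sigma^S$, let $d(k)$ be the number of letters of $k$ that equal $q$. Let $\Gamma(k)$ be the set of strings in $\{0,\dots,q-1\}^S$ that agree with $k$ at all other positions. Applying \eqref{eq:parity} at these $d(k)$ positions gives
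\[
\hat X(i,k)=(-1)^{d(k)}\sum_{k'\in\Gamma(k)}\hat X(i,k').
\]
Every zero of $k$ is a zero of every $k'\in\Gamma(k)$. So if $k$ is popular, then so is $k'$. The popular part of \eqref{eq:identity} therefore equals
\begin{equation}\label{eq:popular}
\sum_{\substack{k'\in\{0,\dots,q-1\}^S\\k'\text{ popular}}}\hat X(i,k')\,\tilde Y_{S,i}(k'),
\qquad\text{where}\quad
\tilde Y_{S,i}(k')=\sum_{\substack{k\text{ popular}\\k'\in\Gamma(k)}}(-1)^{d(k)}\hat Y(i,k).
\end{equation}
By the Chernoff bound, the first sum has at most $q^me^{-mD(\varphi\|1/q)}$ terms.

We precompute $\tilde Y_{S,i}$ for each of the at most $\binom Lmq^{L-m}$ pairs $(S,i)$. For this, take the array $\hat Y(i,\cdot)$, set it to zero at the rare strings, and apply $(y_0,\dots,y_q)\mapsto(y_0-y_q,\dots,y_{q-1}-y_q)$ along each coordinate. This costs $O(m(q+1)^mN_2N_3)$ per pair.

\paragraph{Queries.}
For the rare part of \eqref{eq:identity}, we add at most $(q+1)^m$ stored entries. For the popular part, we compute one inner product of length $N_2$ for each term of \eqref{eq:popular}.
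\end{proof}

\subsection{Separation Schemes}\label{sub:separation}

\begin{definition}
Let $K$ divide $R$. A \emph{$(K,R,\ell)$-separation scheme} consists of scalars $\alpha_{r,g}$, $\beta_{r,h,u}$ and $\gamma_{r,h,v}$, for $r\in[R]$ and $g,h,u,v\in[K]$, such that
\begin{equation}\label{eq:scheme}
\sum_{r\in[R]}\alpha_{r,g}\,\beta_{r,h,u}\,\gamma_{r,h,v}=[g=h]\,[u=v],
\end{equation}
and such that for each pair $(h,v)$ at most $\ell$ of the scalars $\gamma_{r,h,v}$ are non-zero.
\end{definition}

\begin{lemma}\label{lem:scheme}
For every field $\F$ and every $\eta>0$, there are $(K,R,\ell)$-separation schemes over finite extensions of $\F$ with $K$ arbitrarily large and $R\le K^{1+\eta}$. In positive characteristic, they can also be chosen with $\ell\le K^\eta$.
\end{lemma}

The construction in characteristic zero is the equal-sums filter of \cite[Appendix~C]{Uzn26}, which adapts \cite{OAI26a}. We replace the degeneration used there by Behrend's sphere \cite{Beh46}, so that the identity is exact.

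\begin{proof}
Let $s$ be a sufficiently large integer, depending on $\eta$.

\paragraph{Characteristic $p$.}
Let $d\ge(2s)^s$ be a power of $p$, and extend $\F$ so that it contains $\F_d$. Put $K=d^{s-1}$, $R=d^s$ and $\ell=d-1$. Identify $[R]$ with $\F_d^s$. Choose $\Delta\subseteq\F_d$ of size $\lceil d/(2s)\rceil$. Then $|\Delta|^s\ge K$, so we can identify $[K]$ with a subset of $\Delta^s$. For $g\in[K]$, let $f_g$ be the polynomial of degree less than $|\Delta|$ in each variable that is $1$ at $g$ and $0$ on the rest of $\Delta^s$. Its total degree is less than $d/2$, and hence at most $d-2$.

At least $d^{s-1}$ lines of $\F_d^s$ pass through each point $h$. Choose $K$ of them and remove $h$ from each. This gives pairwise disjoint sets $\Lambda_{h,1},\dots,\Lambda_{h,K}$ of size $d-1$. We have $\sum_{t\in\F_d}t^i=0$ for $0\le i\le d-2$, so $f_g$ sums to zero on every line. Thus
\[
-\sum_{r\in\Lambda_{h,v}}f_g(r)=f_g(h)=[g=h].
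\]
Now \eqref{eq:scheme} holds with $\alpha_{r,g}=f_g(r)$, $\beta_{r,h,u}=[r\in\Lambda_{h,u}]$ and $\gamma_{r,h,v}=-[r\in\Lambda_{h,v}]$.

\paragraph{Characteristic zero.}
Let $d\ge2^s$, and put $K=d^{s-3}$ and $\ell=R=(2d)^s\le d^{s+1}$. Inner products of vectors in $G=\{0,\dots,d-1\}^s$ take at most $sd^2\le d^3$ values. So we can identify $[K]$ with a set of vectors in $G$ of equal Euclidean length. For the same reason, for each $h\in[K]$ there are distinct vectors $y_{h,1},\dots,y_{h,K}\in G$ that all have the same inner product with $h$.

The linear map $\pi(y)=\sum_ly_l(2d)^{l-1}$ sends $\{0,\dots,2d-1\}^s$ injectively into $\{0,\dots,R-1\}$. Put $\alpha_{r,g}=r^{\pi(g)}$ and $\beta_{r,h,u}=r^{\pi(y_{h,u})}$. Define $\gamma_{r,h,v}$ by the Vandermonde system
\[
\sum_{r\in[R]}\gamma_{r,h,v}\,r^t=[t=\pi(h+y_{h,v})]\qquad(0\le t<R).
\]
The left side of \eqref{eq:scheme} is then $[g+y_{h,u}=h+y_{h,v}]$. If this equation holds, taking inner products with $h$ gives $\langle g,h\rangle=\langle h,h\rangle$. Since $g$ and $h$ have equal length, this forces $g=h$, and then $u=v$.
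\end{proof}

\subsection{Combining Contractions and Separation}\label{sub:combine}

\begin{theorem}\label{thm:product}
Let $q\ge2$ be an integer, $\mu\in[1/4,1/2]$ a rational number, $1/q\le\varphi<1$ and $x>0$. Suppose that $\nu=\mu\varphi\le1/(q+1)$ and that
\[
a'=a-x(1-\mu)\ln q,\qquad b'=b-x\mu\ln q,\qquad c'=c-xH(\mu)
\]
are positive. Then over every field there is a $(\max\{P_1,P_2\},Q)$-structure for the shape $(a,b,c)$, where
\begin{align*}
P_1&=W(a',b',c')+x\bigl(H(\nu)+(1-\nu)\ln q\bigr),\\
P_2&=b+\max\{a,c\}+x\bigl((1-\mu)\ln q+\mu\ln(1+1/q)\bigr),\\
Q&=\max\{b-x\mu D(\varphi\|1/q),\ x\mu\ln(q+1)\}.
\end{align*}
In positive characteristic the structure is local.
\end{theorem}

We first derive the main results from this theorem. Appendix~\ref{app:numbers} lists the intermediate values.

\begin{proof}[Proof of Theorems~\ref{thm:element} and~\ref{thm:row}]
For Theorem~\ref{thm:element}, take
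\[
\tau_1=0.503260,\qquad\tau_2=0.806647,\qquad\tau_3=0.806692 .
\]
Theorem~\ref{thm:product} with $(q,\mu,\varphi,x)=(3,\,0.36,\,0.35,\,0.22)$ gives a local structure for the shape $(1,\tau_2,1)$ with $P<2.116453$ and $Q<0.806598$. Since $\tau_3-\tau_2+Q<\tau_2$, we have $\get=\tau_2$. The exponents in Theorem~\ref{thm:reduction}(b) are
\begin{align*}
P-\tau_2&<1.309806,& W(1,\tau_3,1)-\tau_3&<1.3099077,\\
\tau_1+\get&=1.309907,& W(1,\tau_3,\tau_1)-\tau_1&<1.3099074 .
\end{align*}
All four are smaller than $1.309908$.

For Theorem~\ref{thm:row}, take $\tau_2=0.4898$ and $\tau_3=0.5103$. Theorem~\ref{thm:product} with $(q,\mu,\varphi,x)=(2,\,0.29,\,0.71,\,0.8)$ gives $P<1.9793$ and $Q<0.4687$. Again $\get=\tau_2$, which is smaller than $0.49$. Also $P-\tau_2<1.4895$ and $W(1,\tau_3,1)-\tau_3<1.48991$. Now apply Theorem~\ref{thm:reduction}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
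We reduce the product to $n^{O(\eta)}$ contraction instances, for an arbitrarily small constant $\eta>0$, and apply Lemma~\ref{lem:contraction} to each of them.

\paragraph{Parameters.}
Take a scheme from Lemma~\ref{lem:scheme} with $K$ a large constant. The field extension has constant degree, so it changes all costs by a constant factor. Let $L_0$ be the least positive integer for which $m_0=\mu L_0$ is an integer and $\binom{L_0}{m_0}\ge K$. For large $K$, minimality gives
\[
e^{(H(\mu)-\eta)L_0}\le K\le e^{H(\mu)L_0}.
\]
Fix distinct $m_0$-element subsets $S_1,\dots,S_K$ of $[L_0]$. Put $j=\lceil x\ln n/L_0\rceil$, $L=jL_0$ and $m=jm_0$, so that $L=x\ln n+O(1)$. Put
\[
N_1=\lceil n^a/q^{L-m}\rceil=O(n^{a'}),\qquad N_2=\lceil n^b/q^m\rceil=O(n^{b'}),\qquad N_3=\lceil n^c/K^j\rceil\le n^{c'+O(\eta)}.
\]

For $0\le t\le j$, split $[tL_0]$ into $t$ consecutive groups of $L_0$ positions. Let $\cS_t$ consist of the sets whose intersection with each group is a copy of one of $S_1,\dots,S_K$. A \emph{stage-$t$ instance} is a contraction instance on $\cS_t$ with block size
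\[
\bigl(q^{(j-t)(L_0-m_0)}N_1,\ \ q^{(j-t)m_0}N_2,\ \ K^{j-t}N_3\bigr).
\]
A stage-$0$ instance is an ordinary matrix product. After padding, the input is such an instance. We add $K-1$ zero instances to it.

\paragraph{One stage.}
We reduce $K$ stage-$t$ instances $(X^h,Y^h)$, $h\in[K]$, with outputs $Z^h$, to $R$ stage-$(t+1)$ instances $(X^{(r)},Y^{(r)})$, $r\in[R]$, with outputs $Z^{(r)}$. Cut the given matrices into blocks
\[
X^h(w)[i',k'],\qquad Y^h_S(k)[k',u],\qquad Z^h(S,i)[i',v],
\]
where $i'\in[q]^{L_0-m_0}$, $k'\in[q]^{m_0}$ and $u,v\in[K]$. These blocks have the size required at stage $t+1$. Write $S\sqcup S_h$ for the member of $\cS_{t+1}$ that extends $S\in\cS_t$ by $S_h$ in the new group. For $y\in[q]^{L_0}$, read restrictions of $y$ in increasing order of position. Define
\begin{align*}
X^{(r)}(w,y)&=\sum_{g\in[K]}\alpha_{r,g}\,X^g(w)\bigl[\,y|_{[L_0]\setminus S_g},\ y|_{S_g}\bigr],\\
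Y^{(r)}_{S\sqcup S_h}(k,k')&=\sum_{u\in[K]}\beta_{r,h,u}\,Y^h_S(k)[k',u].
\end{align*}
We claim that
\begin{equation}\label{eq:decode}
Z^h(S,i)[i',v]=\sum_{r\in[R]}\gamma_{r,h,v}\,Z^{(r)}\bigl(S\sqcup S_h,(i,i')\bigr).
\end{equation}
Indeed, the right side is a sum over $k,k',g,u$ and $r$, in which $y$ is the string that equals $k'$ on $S_h$ and $i'$ elsewhere. Only the scalars depend on $r$. By \eqref{eq:scheme}, summing over $r$ leaves the terms with $g=h$ and $u=v$. These add up to
\[
\sum_{k,k'}X^h(i,k)[i',k']\;Y^h_S(k)[k',v],
\]
which is the left side.

\paragraph{Preprocessing.}
Since $K$ divides $R$, we can split the new instances into groups of $K$ and repeat. Stage $t$ has $K(R/K)^t\le n^{O(\eta)}$ instances. Each has $q^LN_1N_2+K^jq^mN_2N_3=O(n^{a+b}+n^{b+c})$ input entries, and each entry costs $O(1)$ to compute. This is within the exponent $P_2$.

Finally, we apply Lemma~\ref{lem:contraction} to the stage-$j$ instances. Up to $O(\eta)$, the block multiplications have exponent $P_1$. The remaining operations have the three exponents
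\begin{align*}
(q+1)^LN_1N_2:&\quad a+b+x\ln(1+1/q),\\
(q+1)^LN_2N_3:&\quad b+c+x\bigl((1-\mu)\ln q+\ln(1+1/q)-H(\mu)\bigr),\\
\tbinom Lmq^{L-m}(q+1)^mN_2N_3:&\quad b+c+x\bigl((1-\mu)\ln q+\mu\ln(1+1/q)\bigr).
\end{align*}
All three are at most $P_2$, because $q\ge1+1/q$ and $H(\mu)\ge H(1/4)>\ln(1+1/q)$.

\paragraph{Queries.}
By Lemma~\ref{lem:contraction}, an entry of a stage-$j$ output has exponent $Q$. By \eqref{eq:decode}, an entry of the original product is a linear combination of at most $\ell^j$ such entries. In positive characteristic $\ell^j\le n^{O(\eta)}$, so the structure is local.

For row queries, note that the outputs on the right side of \eqref{eq:decode} do not depend on $v$. So a row of a stage-$t$ output is determined by $R$ rows of stage-$(t+1)$ outputs, at cost $O(R)$ per entry. A row of the original product thus needs $R^t$ rows of length $K^{j-t}N_3$ at stage $t$. For each $t$, this is at most $R^jN_3\le n^{c+O(\eta)}$ entries. Hence a row query has exponent $c+Q+O(\eta)$, over every field.
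\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:apps}
There are Monte Carlo algorithms with the following worst-case bounds.
\begin{enumerate}
\item[(i)] The determinant and rank of a possibly singular matrix, over a field of fixed positive characteristic, can be maintained with $O(n^{1.309908})$ field operations per element update.
\item[(ii)] In an $n$-node graph under edge insertions and deletions, reachability queries for pairs of nodes, directed cycle detection and the size of a maximum matching take $O(n^{1.309908})$ time per operation.
\item[(iii)] Single-source reachability and strong connectivity take $O(n^{1.49})$ time per edge update.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the black-box reductions of \cite[Appendix~C]{BNS19}, several of which are due to Sankowski \cite{San04,San07}, to Theorems~\ref{thm:element} and~\ref{thm:row}. The reductions for these problems test whether polynomials vanish, using the Schwartz--Zippel lemma. They need a large field, but not a large characteristic. For the graph problems we can therefore use $\F_{3^k}$ with $k=O(\log n)$. The polylogarithmic cost of its arithmetic is absorbed by the strict inequalities in the proof of the two theorems.
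\end{proof}

\section{The Conditional Lower Bounds Revisited}\label{sec:lower}

The conjectures of \cite{BNS19} concern Boolean products. We compute a Boolean product $UV$ through $UCV$ over $\F_2$, where $C$ is a random diagonal matrix. A zero entry stays zero, and a non-zero entry becomes $1$ with probability $1/2$. So $O(\log n)$ independent repetitions give the right answer with high probability.

\subsection{The v-Hinted and Mv-Hinted Mv Conjectures}

In both problems \cite[Definitions~5.1 and~5.6]{BNS19}, an $n\times n^\tau$ matrix and an $n^\tau\times n$ matrix are known by Phase~2, and Phase~3 asks for one column of their product. Conjectures~5.2 and~5.7 of \cite{BNS19} state that Phase~2 needs $n^{\omega(1,\tau,1)-o(1)}$ time or Phase~3 needs $n^{1+\tau-o(1)}$ time. The balanced case is $\tau=1/2$.

\begin{theorem}\label{thm:hinted}
For every $0<\tau\le0.85$ there is a $\delta>0$ such that, over every field, there is a $(W(1,\tau,1)-\delta,\ \tau-\delta)$-structure for the shape $(1,\tau,1)$. It is local in positive characteristic. Consequently, both conjectures are false for every $\tau\le1/2$, and for every $\tau\le0.85$ with $\omega(1,\tau,1)=W(1,\tau,1)$.
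\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:product} with $(q,\mu,\varphi)=(3,\,0.36,\,0.335)$ and small $x>0$. Then $Q<\tau$. Also $P_2$ tends to $1+\tau<W(1,\tau,1)$ as $x\to0$. To bound $P_1$, we use
\[
(1-\mu)\ln3+H(\mu)>1.3565,\qquad \mu\ln3>0.3955,\qquad H(\nu)+(1-\nu)\ln3<1.3343 .
\]
If $\tau<1/2$, then $W(a',b',c')=a'+c'$ for small $x$, so $P_1\le2-0.02x$.

If $\tau\ge1/2$, bound $W$ by $(ab+bc+ca)^2/(4abc)$. At $(1,\tau,1)$ this function equals $W$ and has gradient $(\frac12+\frac1{4\tau},\,1-\frac1{4\tau^2},\,\frac12+\frac1{4\tau})$. Hence $P_1\le W(1,\tau,1)-g(\tau)x+O(x^2)$, where
\[
g(\tau)=1.3565\Bigl(\frac12+\frac1{4\tau}\Bigr)+0.3955\Bigl(1-\frac1{4\tau^2}\Bigr)-1.3343 .
\]
The function $g$ is concave in $1/\tau$, with $g(1/2)>0.02$ and $g(0.85)>0.001$. So it is positive on the whole interval.

For the two problems, we build the structure for the transposed product in Phase~2 and query one row in Phase~3. For $\tau\le1/2$ we have $W(1,\tau,1)=2\le\omega(1,\tau,1)$.
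\end{proof}

\subsection{The uMv-Hinted uMv Conjecture}

In this problem \cite[Definition~5.11]{BNS19}, Phase~1 gives matrices $U$, $N$ and $V$. Phases~2 and~3 give index lists $I$ and $J$ of lengths $n^{\sigma_1}$ and $n^{\sigma_2}$. Phase~4 asks for one entry $(UN_{I,J}V)_{i,j}$. Conjecture~5.12 of \cite{BNS19} states that at least one of Phases~2, 3 and~4 has exponent at least $\omega(1,\sigma_1,1)$, $\omega(\sigma_2,\sigma_1,1)$ and $\sigma_1+\sigma_2$, respectively. The parameters that balance \eqref{eq:old} are $(\sigma_1,\sigma_2)\approx(0.8067,0.5032)$.

\begin{theorem}\label{thm:umv}
The uMv-hinted uMv conjecture is false for all $\sigma_1\in[0.806,0.807]$ and $\sigma_2\in[0.503,0.504]$.
\end{theorem}

\begin{proof}
In Phase~2 we only store $I$. In Phase~3 we pad the product $V^\top N_{I,J}^\top$ to the shape $(1,\,0.504,\,0.807)$ and apply Theorem~\ref{thm:product} with $(q,\mu,\varphi,x)=(2,\,0.29,\,0.6,\,0.4)$. This has exponent less than $1.804$, whereas $\omega(\sigma_2,\sigma_1,1)\ge1+\sigma_1\ge1.806$. In Phase~4, one row query returns column $j$ of $N_{I,J}V$, and we multiply it by row $i$ of $U$. This has exponent $0.807+Q<1.3087<\sigma_1+\sigma_2$.
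\end{proof}

\subsection{Column Update, Row Query}

Call an algorithm \emph{algebraic} if it is deterministic and accesses field elements only through arithmetic operations and zero tests. For a similar model, Frandsen, Hansen and Miltersen \cite{FHM01} proved linear lower bounds for element updates. The following bound needs no conjecture and allows unlimited preprocessing.

\begin{theorem}\label{thm:column}
Over an infinite field, every algebraic algorithm for dynamic matrix inverse with column updates and row queries has worst-case update or query cost $\Omega(n^{1.5})$.
\end{theorem}

\begin{proof}
Consider the $3n\times3n$ matrix
\[
\begin{pmatrix}\I&B&0\\0&\I&S\\0&0&\I\end{pmatrix},
\]
whose inverse has $BS$ as its upper right block. Suppose that an update reads at most $T_u$ field elements and a query reads at most $T_q$. Start with $S=0$, and set the first $t=\lceil\sqrt n\rceil$ columns of $S$ by $t$ updates. Treat these entries and those of $B$ as indeterminates, and follow the generic branch at each zero test. Since $\F$ is infinite, the answers are correct as elements of $\mathbb K=\F(B,S)$.

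Let $g$ be the list of preprocessed values that the updates read. These are at most $tT_u$ functions of $B$, and every value computed by the updates lies in $\mathbb K_0=\F(g,S)$. Let $\mathcal G$ be the space of all $\Gamma\in\mathbb K^{n\times n}$ for which the derivation $\partial_\Gamma=\sum_{a,b}\Gamma_{ab}\,\partial/\partial B_{ab}$ annihilates $g$. Then $\dim\mathcal G\ge n^2-tT_u$. So for some $i$, the $i$-th rows of the matrices in $\mathcal G$ form a space of dimension at least $n-tT_u/n$.

Now query row $i$. Each value that the query reads is a function of $B$ alone or lies in $\mathbb K_0$. Let $\mathcal N$ be the space of all $\Delta\in\mathbb K_0^{n\times t}$ for which $\partial_\Delta=\sum_{a,b}\Delta_{ab}\,\partial/\partial S_{ab}$ annihilates these values. This imposes at most $T_q$ linear conditions with coefficients in $\mathbb K_0$, so $\dim\mathcal N\ge nt-T_q$.

For $\Delta\in\mathcal N$, the derivation $\partial_\Delta$ also annihilates the answers, which means $B_{i,[n]}\Delta=0$. Apply $\partial_\Gamma$ for $\Gamma\in\mathcal G$. It annihilates $\mathbb K_0$, so $\Gamma_{i,[n]}\Delta=0$. Each column of $\Delta$ is thus confined to a fixed space of dimension at most $tT_u/n$. Vectors that are independent over $\mathbb K_0$ stay independent over $\mathbb K$. Hence $nt-T_q\le t^2T_u/n$, and so $T_u+T_q=\Omega(n^{1.5})$.
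\end{proof}

\section{Open Problems}

\paragraph{Characteristic zero.}
The proof of Theorem~\ref{thm:element} uses the characteristic only in Lemma~\ref{lem:scheme}. Are there separation schemes over $\mathbb Q$ with $R=K^{1+o(1)}$ and $\ell=K^{o(1)}$? They would extend the theorem to characteristic zero.

\paragraph{The true exponent.}
The gain in Theorem~\ref{thm:element} is small because the bottleneck $\tau\approx0.807$ is close to the end of the range in which Strassen's tensor helps. Is there an identity for which Theorem~\ref{thm:hinted} holds for all $\tau<1$, with larger savings? It also remains to find a plausible lower bound for element updates that replaces the refuted conjectures.

\appendix
\section{Numerical Values}\label{app:numbers}

The table evaluates the formulas of Theorem~\ref{thm:product}, rounded to seven decimals. In every column, $W(a',b',c')$ is given by the second branch in the definition of $W$.

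\begin{center}\small
\begin{tabular}{lccc}
\toprule
&Theorem~\ref{thm:element}&Theorem~\ref{thm:row}&Theorem~\ref{thm:umv}\\
\midrule
$(a,b,c)$&$(1,\,0.806647,\,1)$&$(1,\,0.4898,\,1)$&$(1,\,0.504,\,0.807)$\\
$(q,\mu,\varphi,x)$&$(3,\,0.36,\,0.35,\,0.22)$&$(2,\,0.29,\,0.71,\,0.8)$&$(2,\,0.29,\,0.6,\,0.4)$\\
$\nu$&0.126&0.2059&0.174\\
$a'$&0.8453154&0.6062924&0.8031462\\
$b'$&0.7196369&0.3289899&0.4235949\\
$c'$&0.8562480&0.5182787&0.5661393\\
$W(a',b',c')$&1.8218944&1.1320857&1.3896738\\
$x(H(\nu)+(1-\nu)\ln q)$&0.2945577&0.8471214&0.4138848\\
$P_1$&2.1164521&1.9792071&1.8035585\\
$P_2$&1.9841160&1.9775755&1.7478878\\
$x\mu D(\varphi\|1/q)$&0.0000491&0.0211110&0.0023357\\
$x\mu\ln(q+1)$&0.1097945&0.2548781&0.1274390\\
$Q$&0.8065979&0.4686890&0.5016643\\
\bottomrule
\end{tabular}
\end{center}

The proof of Theorem~\ref{thm:element} also uses
\[
W(1,\,0.806692,\,1)-0.806692\approx1.3099076,\qquad W(1,\,0.806692,\,0.50326)-0.50326\approx1.3099073 .
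\]

Finally, we check that the improvement is not an effect of rounding. Suppose that \eqref{eq:old}, evaluated with $W$, were at most $1.309908$. The third term would force $\tau>0.806691$. The second term is non-decreasing in $\tau$ and non-increasing in $\sigma$, and it exceeds $1.309914$ at $(\sigma,\tau)=(0.50325,\,0.806691)$. So $\sigma>0.50325$. But then the first term is $\sigma+\tau>1.30994$, a contradiction.

\begin{thebibliography}{CIMY26}\small
\bibitem[ABZ26]{ABZ26} A. Amanov, M. van den Berg, J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.
\bibitem[AV26]{AV26} J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem[Beh46]{Beh46} F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.
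\bibitem[BNS19]{BNS19} J. van den Brand, D. Nanongkai, T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. \emph{FOCS} 2019. arXiv:1905.05067.
\bibitem[CIMY26]{CIMY26} T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.
\bibitem[FHM01]{FHM01} G. S. Frandsen, J. P. Hansen, P. B. Miltersen. Lower bounds for dynamic algebraic problems. \emph{Information and Computation} 171, 2001.
\bibitem[IKOS04]{IKOS04} Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai. Batch codes and their applications. \emph{STOC} 2004.
\bibitem[KL26]{KL26} S. R. Karingula, S. Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.
\bibitem[L\"u26]{Lu26} H. L\"u. Polynomial separation of a shared tensor leg and matrix multiplication in arbitrary characteristic. arXiv:2610.18914, 2026.
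\bibitem[Maj26]{Maj26} R. Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.
\bibitem[OAI26a]{OAI26a} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.
\bibitem[OAI26b]{OAI26b} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 2026.
\bibitem[San04]{San04} P. Sankowski. Dynamic transitive closure via dynamic matrix inverse. \emph{FOCS} 2004.
\bibitem[San07]{San07} P. Sankowski. Faster dynamic matchings and vertex connectivity. \emph{SODA} 2007.
\bibitem[Sch81]{Sch81} A. Sch\"onhage. Partial and total matrix multiplication. \emph{SIAM J. Comput.} 10, 1981.
\bibitem[Str87]{Str87} V. Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.} 375/376, 1987.
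\bibitem[Uzn26]{Uzn26} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.
\bibitem[VW26]{VW26} V. Vassilevska Williams. The exponents for rectangular matrix multiplication are also tight. Manuscript, 2026.
\end{thebibliography}

\end{document}
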